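\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator{\Laz}{Laz}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\fil}{fil}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\holim}{holim}

\title{On arithmetic approximations to the $K(n)$-local sphere}
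\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study an arithmetic subgroup $\Gamma$ of the height $n$ Morava stabilizer group $\GG_n$, formed from the $p$-units of a division algebra over an imaginary quadratic field. Both groups have dimension $n^2$, and we show that the degree of $B\Gamma \to B\GG_n$ is a product of $p$-adic $L$-values. When this degree is a unit, the $K(n)$-local sphere is a retract of $E_n^{h\Gamma}$. We verify the condition at all heights for every prime $p \le 13$, in particular for $p=2$, and obtain a splitting at height $2$ for every $p \ge 5$ not dividing the Bernoulli number $B_{p-3}$. Finally, we show that irregular primes can obstruct the splitting, and that no combination of the isogenies used to build the spectra $Q(\ell)$ can provide one.
\end{abstract}

\maketitle

\tableofcontents

The $K(1)$-local sphere is the homotopy fixed point spectrum of $p$-adic $K$-theory under a discrete group of Adams operations. Building on \cite{GHMR}, Behrens \cite{Beh1} introduced a spectrum $Q(\ell)$ meant to play the same part at height $2$. He showed in \cite{Beh2} that its $K(2)$-localization is $(E_2^{h\Gamma_\ell})^{h\mathrm{Gal}}$, where $\Gamma_\ell$ is the group of $\ell$-power quasi-isogenies of a supersingular elliptic curve. Behrens and Lawson determined the closure of $\Gamma_\ell$ in the Morava stabilizer group \cite{BL}, and used unitary groups to construct analogous spectra at every height \cite{TAF}.

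The spectrum $Q(\ell)$ does not see the whole sphere. Behrens conjectured that it accounts for half, and proved this for $p=3$ and $\ell=2$. At the prime $2$, Behrens and Ormsby \cite{BO} found that $Q(3)$ reproduces the divided $\beta$-family, gave evidence that $Q(5)$ detects classes which $Q(3)$ misses, and suggested using the two together. Behind this work lies a general question. Is there an arithmetic subgroup $\Gamma < \GG_n$ for which the unit map
$$ S_{K(n)} \longrightarrow E_n^{h\Gamma} $$
loses no information?

We will see that isogenies of elliptic curves cannot supply such a group, however many primes are combined. This paper constructs such groups, at every height, from a different source. Let $F$ be an imaginary quadratic field with character $\chi$, in which $p$ splits as $\pp\bar\pp$. Let $\OO$ be a maximal order in the division algebra over $F$ with invariants $1/n$ at $\pp$, $-1/n$ at $\bar\pp$, and $0$ elsewhere. Put
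$$ \Gamma = \OO[1/p]^\times/p^{\ZZ} < \GG_n. $$
The same algebras occur in \cite{TAF}, as endomorphism algebras of abelian varieties. The groups used there are required to preserve a polarization, and ours is not. In consequence $\Gamma$ acts properly and cocompactly on $\RR^{n^2}$, so it has the same dimension as $\GG_n$, and the inclusion has a degree. We prove that, up to a $p$-adic unit,
$$ \deg \Gamma = \frac{\log_p \alpha}{p\, w_F} \prod_{k=2}^n \tfrac14\, L(1-k,\chi^k)\, L_p(k,\chi^{k+1}\omega^{1-k}). $$
Here $\alpha$ generates the first principal power of $\bar\pp$, $w_F$ is the number of roots of unity in $F$, and $\omega$ is the Teichm\"uller character. We also prove that $S_{K(n)}$ \emph{is a retract of} $E_n^{h\Gamma}$ \emph{whenever the degree is a unit}. For $p=2$ and $F=\QQ(\sqrt{-7})$ this holds for all $n$.

The hypothesis is a regularity condition in the sense of Kummer, and for given $p$ and $F$ a finite computation decides it at all heights at once. We do not know that every regular prime admits a suitable $F$. At an irregular prime no $F$ works at all heights. We also make no claim that the unit map is an equivalence.

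Several earlier results are close to ours. Borel \cite{Bor2} computed his regulator using the volumes of manifolds of this kind, and our degree formula is a $p$-adic counterpart of that computation. For $n=2$, $p=3$ and $F=\QQ(\sqrt{-2})$, the norm one subgroup of $\Gamma$ appears in the work of Calegari and Dunfield \cite{CD} on rational homology spheres. Boston and Ellenberg \cite{BE} showed that the pro-$3$ completion arising there is analytic. Calegari \cite{Cal} computed the stable homology of the $\pp$-congruence subgroups of $SL_N(\OO_F)$ at ``very regular'' primes, a hypothesis of the same nature as ours. His result concerns degrees which are small compared with $N$, whereas a splitting is governed by the top degree.

The paper is arranged as follows. Section~\ref{sec:lattices} defines the groups and their degrees, and states the main results.

Section~\ref{sec:degree} proves the degree formula. We compare the Lazard classes of $\GG_n$ with the Borel classes of $SL_n(\CC)$ by way of the $K$-theory of $F$, and evaluate the latter with a Tamagawa number.

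Section~\ref{sec:split} constructs the retraction. The main point is that the tangent bundle of $B\Gamma$ extends, $p$-adically, over $B\GG_n$. This lets us define a wrong-way map even when the groups have $p$-torsion.

Section~\ref{sec:comp} computes the $L$-values, first at small primes and then at height $2$. It ends with the two negative results mentioned above.

We assume familiarity with Morava $E$-theory and with Kubota--Leopoldt $L$-functions \cite{Was}. For strong approximation and the other standard facts on arithmetic groups we refer to \cite{PR}. The results we need on regulators are stated in \S\ref{subsec:reg}. We write $a \sim b$ if $a=ub$ with $u \in \ZZ_p^\times$.

\section{Lattices in the Morava stabilizer group}\label{sec:lattices}

\subsection{Definitions}

Fix $p$, $n \ge 1$, and $F \subset \CC$ as above, with discriminant $d_F$. Let $D = \OO \otimes \QQ$, and identify $F_\pp$ with $\QQ_p$, so that $\alpha \in \ZZ_p^\times$. Let $E=E_n$ be the Morava $E$-theory of the Honda formal group over $\FF_{p^n}$. It is acted on by the extended stabilizer group
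$$ G := \GG_n = D_\pp^\times/p^\ZZ, $$
a compact $p$-adic Lie group of dimension $d := n^2$. Let $\Gamma^1 < \Gamma$ be the group of elements of $\OO$ of reduced norm $1$.

Let $X$ be the space of positive definite hermitian $n \times n$ matrices $h$ of determinant $1$. The group $PGL_n(\CC)$ acts by $g \cdot h = |\det g|^{-2/n} ghg^*$. Choose a field isomorphism $\CC_p \cong \CC$ which is the identity on $F$, and a splitting of $D_\pp$ over $\CC_p$. These give a homomorphism
$$ \rho: G \to PGL_n(\CC_p) \cong PGL_n(\CC), $$
continuous for the $p$-adic topology.

A \emph{lattice} is a subgroup $\Lambda < G$, with a homomorphism $\Lambda \to \RR$, such that the action on $X \times \RR \cong \RR^d$ by $\rho$ and by translations is properly discontinuous and cocompact. This action preserves orientation. Lattices are always regarded as discrete groups. An equivariant triangulation of $X \times \RR$ exhibits $E^{h\Lambda}$ as the totalization of a semi-cosimplicial $E_\infty$-ring of length $n^2$, whose terms are finite products of spectra $E^{hK}$ with $K$ finite. In this respect $E^{h\Lambda}$ resembles $Q(\ell)$.

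\begin{lemma}\label{lem:lattice}
For $z \in \ZZ_p^\times$ of infinite order, $\Gamma^1 \times z^\ZZ$ is a lattice. The group $\Gamma$ is a lattice, and contains $\Gamma^1 \times \alpha^\ZZ$ with index $n^2 w_F$.
\end{lemma}

\begin{proof}
Since $D$ is a division algebra, $\Gamma^1$ is discrete and cocompact in $SL_n(\CC)$. The central element $z$ acts trivially on $X$, and we let it translate $\RR$ by $1$.

An element of $\OO[1/p]$ of reduced norm $1$ lies in $\OO$, because $D_\pp$ and $D_{\bar\pp}$ are division algebras. By Eichler's norm theorem, $\Nrd$ maps $\OO[1/p]^\times$ onto $\OO_F[1/p]^\times = \mu_F \times p^\ZZ \times \alpha^\ZZ$. Hence $\Gamma/\Gamma^1 \cong \mu_F \times \ZZ/n \times \alpha^\ZZ$, and the class of $\alpha$ corresponds to $\alpha^n$. This gives the index. Let $\Gamma$ translate $\RR$ by $(v_{\bar\pp}-v_\pp)\circ\Nrd$.
\end{proof}

\subsection{The degree of a lattice}\label{subsec:deg}

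For $i \ge 2$ put $U_i = 1+p^i\OO_\pp$ and $G_i = G/U_i$. The groups $U_i$ are uniform pro-$p$ groups, and we recall the following from \cite{Laz}.
\begin{itemize}
\item $U_i$ is a torsion-free Poincar\'e duality group of dimension $d$, and $H^*_c(U_i;\FF_p)$ is the exterior algebra on $H^1_c$.
\item $H^d_c(U_i;\ZZ_p) \cong \ZZ_p$. The group $G$ acts trivially on it, since the adjoint representation has determinant $1$. Choose a generator $u_i$.
\item Corestriction from $U_{i+1}$ to $U_i$ is an isomorphism in degree $d$. With $\FF_p$ coefficients it is zero in all other degrees, being dual to restriction.
\end{itemize}

For a lattice $\Lambda$, the quotient
$$ M_i := \Lambda \backslash (X \times \RR \times G_i) $$
is a closed oriented $d$-manifold, on which $G_i$ acts preserving the orientation and permuting the components transitively. We have $(M_i)_{hG_i} \simeq B\Lambda$. Thus $M_i$ is the homotopy fiber of $B\Lambda \to BG_i$, and it maps to $BU_i$. Define
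$$ \deg \Lambda := \langle u_i, [M_i] \rangle \in \ZZ_p. $$

It is convenient to rewrite this. Let $[\Lambda] \in H_d(\Lambda;\QQ)$ be the fundamental class of a torsion-free subgroup of finite index, divided by the index. Define $[\Gamma^1] \in H_{d-1}(\Gamma^1;\QQ)$ in the same way, using $X$. Regard $u_i$ as an element of $H^d_c(G;\QQ_p) = H^d_c(U_i;\QQ_p)$. Counting the components of $M_i$ gives
\begin{equation}\label{eq:deg}
\deg \Lambda = [G:U_i]\, \langle u_i, [\Lambda] \rangle.
\end{equation}
Since $u_i$ restricts to $[U_i:U_{i+1}]\,u_{i+1}$ up to a unit, the degree is well defined up to a unit. Passing to a subgroup of finite index multiplies it by the index.

\subsection{Statement of results}

Put
$$ \LL_1 := \frac{\log_p\alpha}{p\,w_F}, \qquad \LL_k := \tfrac14\, L(1-k,\chi^k)\, L_p(k,\chi^{k+1}\omega^{1-k}) \quad (k \ge 2). $$
All Dirichlet characters are taken to be primitive, so $L(s,\chi^k)=\zeta(s)$ for $k$ even. For $p=2$, $\omega$ has conductor $4$. Each $\LL_k$ lies in $\ZZ_p$ (Proposition~\ref{prop:crit}).

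\begin{thm}\label{thm:degree}
For all $p$, $n$ and $F$ we have
$$ \deg \Gamma \sim \LL_1 \LL_2 \cdots \LL_n, \qquad \deg(\Gamma^1 \times z^\ZZ) \sim n^2\,\frac{\log_p z}{p}\, \LL_2 \cdots \LL_n. $$
\end{thm}

\begin{thm}\label{thm:split}
Let $\Lambda$ be a lattice.
\begin{enumerate}
\item If $\deg \Lambda$ is a unit, then $S_{K(n)} \to E^{h\Lambda}$ admits a retraction.
\item The restriction $H^*_c(G;A) \to H^*(\Lambda;A)$ admits a retraction, natural in the finite $p$-primary $G$-module $A$, if and only if $\deg\Lambda$ is a unit. In that case $H^*_c(G;E_*) \to H^*(\Lambda;E_*)$ is split injective.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:small}
For $p = 2,3,5,7,11,13$, let $d_F = -7,-8,-4,-3,-8,-4$ respectively. Then $S_{K(n)}$ is a retract of $E_n^{h\Gamma}$ for every $n \ge 1$.
\end{thm}

\begin{thm}\label{thm:two}
Let $n=2$, let $p \ge 5$ be a prime not dividing $B_{p-3}$, and let $\ell$ be a topological generator of $\ZZ_p^\times$. Then there is an $F$ such that $S_{K(2)}$ is a retract of $E_2^{h(\Gamma^1 \times \ell^\ZZ)}$.
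\end{thm}

\begin{rmk}
The maps in Theorem~\ref{thm:split} factor through the underlying discrete group $G^\delta$. So in the cases above, $H^*_c(G;A) \to H^*(G^\delta;A)$ is split injective. This is a $p$-adic analog of a theorem of Milnor on real Lie groups \cite{Mil}.
\end{rmk}

\section{The degree of $\Gamma$}\label{sec:degree}

\subsection{Overview of the technique}

We prove Theorem~\ref{thm:degree} in three steps.
\begin{description}
\item[Step 1] Express $u_i$ in terms of Lie algebra cohomology and Haar measure.
\item[Step 2] Show that the $p$-adic and real classes defined by one primitive Lie algebra cocycle restrict to multiples of a single rational class on $\Gamma^1$, with known coefficients.
\item[Step 3] Evaluate the product of the real classes, which is a volume.
\end{description}

\subsection{Lazard classes}

Let $\mathfrak{g} = D_\pp$ be the Lie algebra of $G$. Lazard's theorem gives a ring isomorphism
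$$ \Laz: H^*(\mathfrak{g};\QQ_p) \to H^*_c(G;\QQ_p), $$
and likewise for $GL_N(\ZZ_p)$, natural for homomorphisms between these groups. Every class is represented by a locally analytic cocycle, and the inverse of $\Laz$ is induced by
$$ f_1 \otimes \cdots \otimes f_j \mapsto df_1(1) \wedge \cdots \wedge df_j(1). $$
See \cite{Laz} and \cite[\S 1.4]{HK}. A nonzero form $\varphi \in \bigwedge^d \mathfrak{g}^*$ also determines a Haar measure $|\varphi|$ on $G$, whose total mass is a rational number.

\begin{lemma}\label{lem:lazard}
For every lattice $\Lambda$ and every such $\varphi$,
$$ \deg \Lambda \sim \vol(G,|\varphi|)\, \langle \Laz \varphi, [\Lambda] \rangle. $$
\end{lemma}

\begin{proof}
Scaling $\varphi$ changes the right side by a unit. So take $\varphi = dx_1 \wedge \cdots \wedge dx_d$, where the $x_j$ are the coordinates of $\log g$ in a basis of $\OO_\pp$. Then $U_i$ has volume $p^{-id}$. By (\ref{eq:deg}) it suffices to show that $p^{-id}\Laz\varphi$ generates $H^d_c(U_i;\ZZ_p)$ for large $i$.

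Represent $\Laz\varphi$ by a normalized locally analytic cocycle $c$. Every monomial in its Taylor series involves each of the $d$ arguments. Hence
$$ c = \sum_J c_J\, x_{j_1} \otimes \cdots \otimes x_{j_d} + (\text{terms of degree} > d), \qquad \sum_J c_J\, dx_{j_1} \wedge \cdots \wedge dx_{j_d} = \varphi. $$
Choose $a \ge 0$ with all $p^a c_J$ integral, and put $y_j = p^{-i}x_j$ on $U_i$. For large $i$, the $y_j$ are homomorphisms modulo $p^{a+2}$, the cocycle $p^{a-id}c$ is $\ZZ_p$-valued on $U_i$, and
$$ p^{a-id} c \equiv \sum_J p^a c_J\, y_{j_1} \cup \cdots \cup y_{j_d} \pmod{p^{a+1}}. $$
The classes $y_j \in H^1_c(U_i;\ZZ/p^{a+1})$ anticommute. Their squares vanish, since $y_j \cup y_j$ is, up to sign, the coboundary of $\binom{y_j}{2}$. So $p^{a-id}c$ reduces to the class $p^a y_1 \cdots y_d$ in
$$ H^d_c(U_i;\ZZ/p^{a+1}) = H^d_c(U_i;\ZZ_p)/p^{a+1}. $$
The product $y_1 \cdots y_d$ is nonzero modulo $p$. Therefore $p^{a-id}c$ represents $p^a$ times a generator.
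\end{proof}

\subsection{Recollections about regulators}\label{subsec:reg}

For $k \ge 1$ consider the Lie algebra cocycle
$$ \tau_k(A_1,\dots,A_{2k-1}) := \frac{(k-1)!}{(2k-1)!} \sum_\sigma \operatorname{sgn}(\sigma) \operatorname{Tr}(A_{\sigma(1)} \cdots A_{\sigma(2k-1)}) $$
on $\mathfrak{gl}_N$. Up to sign it is the suspension of the $k$th component of the Chern character. Using the reduced trace, we define $\tau_k$ on $D$ by the same formula.

Let $R$ be the localization of $\OO_F$ at $\pp$, a subring of both $\ZZ_p$ and $\CC$. For $k \ge 2$ define
$$ b_k^p \in H^{2k-1}(GL(R);\QQ_p), \qquad b_k^\infty \in H^{2k-1}(GL(R);\CC) $$
as follows. The first is the restriction of $\Laz \tau_k$. The second is the class of the invariant form $\frac12\tau_k(h^{-1}dh)$ on the space of positive definite hermitian matrices. Both are additive under block sum, because $\tau_k$ is. They may be evaluated on $K_{2k-1}(R) \otimes \QQ = K_{2k-1}(F) \otimes \QQ$ through the Hurewicz map. This vector space is one dimensional \cite{Bor1}.

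We use three published results, which between them fix all constants.
\begin{enumerate}
\item The class $b_k^\infty$ induces Beilinson's regulator, up to sign. Indeed $\tau_k(h^{-1}dh)$ represents Borel's regulator in the Chern character normalization, and this is twice Beilinson's by Burgos \cite[Thm.~10.9]{Bur}.
\item The class $b_k^p$ induces the syntomic regulator, up to sign. Huber and Kings \cite[Thm.~1.3.2 and its proof]{HK} show that $(k-1)!\Laz\tau_k$ induces the $k$th syntomic Chern class. On $K_{2k-1}$ the Chern character is this class divided by $\pm(k-1)!$.
\item The $p$-adic Beilinson conjecture holds for Dirichlet characters, with the same rational factor at $p$ and at $\infty$. This goes back to Gros, and we use the form in \cite[\S 4]{BBJR}. Both regulators send the cyclotomic element $[\zeta]_k$ to $\pm(k-1)!$ times the appropriate polylogarithm of $\zeta$ \cite{dJ,BdJ}, and Coleman \cite{Col} expresses $p$-adic $L$-values by the same sums of polylogarithms as complex ones.
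\end{enumerate}
For the character $\chi^{k+1}$ these combine to give the following statement.

\begin{thm}[\cite{Bur,HK,BBJR}]\label{thm:reg}
Let $k \ge 2$. Put $\delta_k = \sqrt{d_F}$ for $k$ even and $\delta_k=1$ for $k$ odd. There is a generator $\xi_k$ of $K_{2k-1}(F) \otimes \QQ$ with
\begin{align*}
\langle b_k^\infty, \xi_k \rangle &= \pm\,\delta_k\, L(k,\chi^{k+1}), \\
\langle b_k^p, \xi_k \rangle &= \pm\,\delta_k\, (1-p^{-k})^{-1} L_p(k,\chi^{k+1}\omega^{1-k}).
\end{align*}
\end{thm}

\begin{lemma}\label{lem:rational}
For $k \ge 2$ there is a class $\beta_k \in H^{2k-1}(\Gamma^1;\QQ)$ such that, on $\Gamma^1$,
$$ \Laz \tau_k = \langle b_k^p,\xi_k \rangle\, \beta_k, \qquad [\tfrac12\tau_k(h^{-1}dh)] = \langle b_k^\infty,\xi_k \rangle\, \beta_k. $$
\end{lemma}

\begin{proof}
By the Milnor--Moore theorem, $H_*(GL(R);\QQ)$ is the free graded commutative algebra on $K_{*>0}(R) \otimes \QQ$. A class which is additive under block sum vanishes on decomposables, so it is determined by its values on $K$-theory. Hence $b_k^p$ and $b_k^\infty$ are the indicated multiples of the rational additive class $b_k$ with $\langle b_k,\xi_k \rangle = 1$.

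Left multiplication on $\OO \otimes_{\OO_F} R$ gives a representation $\Gamma^1 \to GL_{n^2}(R)$. Over a splitting field it is $n$ copies of the standard representation, so $\tau_k$ pulls back to $n\tau_k$. Take $\beta_k$ to be the pullback of $b_k/n$.
\end{proof}

\subsection{Computation of the volumes}

Put
$$ \Omega := \tau_2 \wedge \cdots \wedge \tau_n, \qquad \kappa := p^{-n(n-1)/2}\,\frac{1-p^{-n}}{1-p^{-1}}. $$
Since $2+\cdots+n = n(n-1)/2+(n-1)$, we have
\begin{equation}\label{eq:kappa}
\kappa \sim \prod_{k=2}^n (1-p^{-k}).
\end{equation}
The volume of $\Gamma^1 \backslash X$ will mean the volume for a torsion-free subgroup of finite index, divided by the index.

\begin{prop}\label{prop:vol}
We have $\vol(G,|\tau_1 \wedge \Omega|) = n(1-p^{-1})\kappa$, and
$$ \vol(\Gamma^1 \backslash X, |\Omega(h^{-1}dh)|) = \kappa^{-2} \prod_{k=2}^n |d_F|^{k-1/2}\, \frac{(k-1)!}{(2\pi)^k}\, \zeta_F(k)\,(1-p^{-k})^2. $$
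\end{prop}

\begin{proof}
The forms $(2\pi i)^{-k}(k-1)!\,\tau_k$ represent, up to sign, the suspensions of the Chern classes. These are exterior generators of $H^*(U(n);\ZZ)$. Hence
$$ \vol(U(n),|\tau_1 \wedge \Omega|) = \prod_{k=1}^n \frac{(2\pi)^k}{(k-1)!}, \qquad \vol(SU(n),|\Omega|) = \prod_{k=2}^n \frac{(2\pi)^k}{(k-1)!}. $$
The first product is also the classical volume of $U(n)$ for the form $\bigwedge dx_{ij}$ in the matrix entries. Both forms are rational, so $\tau_1 \wedge \Omega = \pm\bigwedge dx_{ij}$ on $\mathfrak{gl}_n$.

It follows that at a finite place $v$ of $F$, the measure $|\tau_1 \wedge \Omega|$ gives $\OO_v$ the volume $[\OO_v^\vee:\OO_v]^{-1/2}$, where $\OO_v^\vee$ is the dual lattice for the reduced trace. This volume is $1$ if $v \nmid p$, and $p^{-n(n-1)/2}$ if $v \mid p$. Now $\tau_1 = d\log\Nrd$, and $\Nrd$ maps $\OO_v^\times$ onto $\OO_{F,v}^\times$. So the norm one subgroup $\OO_v^1$ satisfies
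$$ \vol(\OO_v^1,|\Omega|) = \begin{cases} \prod_{k=2}^n (1-Nv^{-k}), & v \nmid p, \\ \kappa, & v \mid p. \end{cases} $$
Since $\OO_\pp^\times$ has index $n$ in $G$, this also gives the first formula.

At the complex place the Tamagawa measure is $|\Omega \wedge \bar\Omega|$. Choose complex coordinates $z_j = s_j+it_j$ on $\mathfrak{sl}_n(\CC)$ in which $\mathfrak{su}(n)$ is the real subspace and $|\Omega|$ restricts to $\prod ds_j$ on it. Then $|\Omega \wedge \bar\Omega| = \prod ds_j \prod 2\,dt_j$. The derivative of $g \mapsto gg^*$ at the identity kills $\mathfrak{su}(n)$ and doubles $i\,\mathfrak{su}(n)$. So $|\Omega \wedge \bar\Omega|$ is the product of $|\Omega|$ on the fiber $SU(n)$ and $|\Omega(h^{-1}dh)|$ on the base $X$.

The group $SL_1(D)$ has Tamagawa number $1$ \cite{Weil} and satisfies strong approximation. Therefore
$$ \vol(\Gamma^1\backslash X) \cdot \vol(SU(n)) \cdot \prod_{v \nmid \infty} \vol(\OO_v^1) = |d_F|^{(n^2-1)/2}. $$
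Substitute the local volumes, and use $(n^2-1)/2 = \sum_{k=2}^n (k-\frac12)$.
\end{proof}

\subsection{Computation of the degree}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
The functional equations give
\begin{align*}
|\zeta(1-k)| &= 2\,\frac{(k-1)!}{(2\pi)^k}\,\zeta(k), && k \text{ even}, \\
|L(1-k,\chi)| &= 2\,\frac{(k-1)!}{(2\pi)^k}\,|d_F|^{k-1/2} L(k,\chi), && k \text{ odd}.
\end{align*}
Put $e_k=k-1$ for $k$ even and $e_k=0$ for $k$ odd. Since $\zeta_F(k)=\zeta(k)L(k,\chi)$, Theorem~\ref{thm:reg} gives in both cases
$$ \tfrac12\, |d_F|^{k-1/2}\, \frac{(k-1)!}{(2\pi)^k}\, \zeta_F(k) = \tfrac14\, |d_F|^{e_k}\, |L(1-k,\chi^k)| \cdot |\langle b_k^\infty,\xi_k \rangle|. $$
The product of the forms $\frac12\tau_k(h^{-1}dh)$ for $2 \le k \le n$ is $2^{1-n}\Omega(h^{-1}dh)$. So Proposition~\ref{prop:vol} and the real half of Lemma~\ref{lem:rational} yield an equality of rational numbers
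$$ \langle \beta_2 \cdots \beta_n, [\Gamma^1] \rangle = \pm\,\kappa^{-2} \prod_{k=2}^n \tfrac14\, |d_F|^{e_k} L(1-k,\chi^k)\,(1-p^{-k})^2. $$
Now apply the $p$-adic halves of Lemma~\ref{lem:rational} and Theorem~\ref{thm:reg}. Since $\sqrt{d_F} \in \ZZ_p^\times$, we obtain from (\ref{eq:kappa})
$$ \langle \Laz\Omega, [\Gamma^1] \rangle \sim \kappa^{-2} \prod_{k=2}^n (1-p^{-k})\,\LL_k \sim \kappa^{-1}\LL_2 \cdots \LL_n. $$

The class $\Laz\tau_1 = \log_p\Nrd$ vanishes on $\Gamma^1$ and takes the value $n\log_p z$ on $z$. Lemma~\ref{lem:lazard}, with $\varphi = \tau_1 \wedge \Omega$, therefore gives
$$ \deg(\Gamma^1 \times z^\ZZ) \sim n(1-p^{-1})\kappa \cdot n\log_p z \cdot \kappa^{-1}\LL_2 \cdots \LL_n. $$
This is the second formula. For the first, take $z=\alpha$ and divide by the index $n^2w_F$.
\end{proof}

\section{Splitting off the sphere}\label{sec:split}

Fix a lattice $\Lambda$. We will construct a wrong-way map from $E^{h\Lambda}$ to a spectrum which turns out to be the sphere. Such a map is naturally twisted by the tangent bundle, so we deal with that first.

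\subsection{Extending the tangent bundle}

Let $H=PGL_n$, and let $BH$ be the classifying space of the Lie group $H(\CC)$. The equivariant bundle $TX \oplus \RR$ defines an oriented $d$-dimensional vector bundle $\nu$ on $BH$. Its pullback along $\rho: B\Lambda \to BH$ is the tangent bundle of $B\Lambda \simeq (X \times \RR)_{h\Lambda}$.

The space $BH$ is simply connected and of finite type. Truncating its Bousfield--Kan tower \cite{BK} gives a tower $(T_m)$ under $BH$ such that
$$ \colim_m H^*(T_m;\FF_p) = H^*(BH;\FF_p), $$
and each $T_m$ is simply connected, with finitely many nonzero homotopy groups, all finite $p$-groups.

The proof of the next lemma borrows from work on the homology of Lie groups made discrete, where \'etale cohomology and rings of functions are used in a similar way (compare \cite{Sus}).

\begin{lemma}\label{lem:extend}
After passing to a subsequence of the $U_i$, there is a map of towers $(BG_m) \to (T_m)$ and a commutative diagram of towers
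$$ \begin{array}{ccc} B\Lambda & \longrightarrow & BH \\ \downarrow && \downarrow \\ BG_m & \longrightarrow & T_m. \end{array} $$
\end{lemma}

\begin{proof}
Let $T$ be any one of the $T_m$. For a scheme $Z$, let $T(Z)$ be the space of maps from the \'etale homotopy type of $Z$ to $T$. If $Z$ has finite type over $\CC$, the comparison theorem \cite{AM} gives a natural equivalence $T(Z) \simeq \Map(Z(\CC),T)$.

For a profinite set $P$, let $Z_P$ be the spectrum of the ring of continuous functions $P \to \CC_p$. We claim that
$$ T(Z_P) \simeq \colim_{P'} \Map(P',T), $$
where $P'$ runs over the finite quotients of $P$. Consider an \'etale cover of $Z_P$. Each point of $P$ lifts to it, since $\CC_p$ is algebraically closed. In a standard \'etale chart, this lift is a simple root of a polynomial with continuous coefficients. By Hensel's lemma it extends to a section over a clopen neighborhood. Compactness of $P$ then gives a global section. Thus $Z_P$ has no higher \'etale cohomology, and $H^0(Z_P;\FF_p)$ is the ring of continuous functions $P \to \FF_p$. This proves the claim for the spaces $K(\FF_p,j)$, and it follows for $T$ by induction along a refined Postnikov tower.

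Since $H$ is affine, a continuous map $P \to H(\CC_p)$ is the same thing as a morphism $Z_P \to H$ over $\CC_p$. So $\rho$ gives maps of simplicial schemes over $\CC_p \cong \CC$,
$$ \coprod_{\Lambda^\bullet} \Spec\CC \longrightarrow Z_{G^\bullet} \longrightarrow H^\bullet. $$
Apply $T(-)$ and totalize. As $T$ is truncated, totalization commutes with the filtered colimit, and we get maps
$$ \Map(BH,T) \longrightarrow \colim_i \Map(BG_i,T) \longrightarrow \Map(B\Lambda,T), $$
natural in $T$. By naturality of the comparison theorem, the composite is restriction along $B\Lambda \to BH$. Evaluating on the maps $BH \to T_m$ gives the required diagram in pro-spaces. A map of towers in pro-spaces is represented levelwise after passing to a subsequence of the source.
\end{proof}

We keep the notation $U_i$ for the subsequence. Let $W_m := BG_m \times_{T_m} BH$ be the homotopy pullback. It receives a map from $B\Lambda$, and it carries the bundle $\nu$. For $i \le m$ let
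$$ W_{m,i} := B(U_i/U_m) \times_{T_m} BH $$
be its covering space with group $G_i$. We obtain $G_i$-equivariant maps $M_i \to W_{m,i}$ under which $\nu$ pulls back to $TM_i$. The covering $M_{i+1} \to M_i$ is the pullback of $W_{m,i+1} \to W_{m,i}$.

\begin{lemma}\label{lem:EM}
Each $H^j(W_{m,i};\FF_p)$ is finite, and $\colim_m H^*(W_{m,i};\FF_p) = H^*_c(U_i;\FF_p)$.
\end{lemma}

\begin{proof}
Consider the Eilenberg--Moore spectral sequences
$$ \operatorname{Tor}^{H^*T_m}\bigl(H^*(U_i/U_m),\, H^*BH\bigr) \Rightarrow H^*W_{m,i}. $$
Since $T_m$ is simply connected, total degree $j$ consists of finite groups in homological degrees at most $j$. We may therefore pass to the colimit over $m$. The $E_2$-term becomes $\operatorname{Tor}^{H^*BH}(H^*_c U_i, H^*BH) = H^*_cU_i$.
\end{proof}

\subsection{The wrong-way map}

A \emph{system} is a sequence of spectra $Y_i$ with $G_i$-action, together with $G_{i+1}$-equivariant maps $Y_i \to Y_{i+1}$. Actions are meant in the Borel sense. We need three examples.
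\begin{itemize}
\item The constant system $S$, given by the sphere spectrum with trivial action.
\item The system $S^M$ of Spanier--Whitehead duals $S^{M_i}$ of the spaces $(M_i)_+$, with maps dual to the coverings.
\item The system $I$ of limits of Thom spectra $I_i := \holim_{m \ge i} W_{m,i}^{-\nu}$, with maps given by the transfers of the coverings $W_{m,i+1} \to W_{m,i}$.
\end{itemize}
The last is a twisted form of the dualizing sphere of \cite{BGHS}, which is likewise a colimit along transfers.

Equivariant Atiyah duality identifies $S^{M_i}$ with $M_i^{-TM_i}$, and the dual of a covering with its transfer. Transfers are natural for pullbacks of coverings. So the maps $M_i \to W_{m,i}$ give the second of two maps of systems
\begin{equation}\label{eq:systems}
S \longrightarrow S^M \longrightarrow I.
\end{equation}
The first is the unit. Because systems are indexed on a sequence, no coherence is needed beyond an equivariant homotopy in each square.

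\begin{prop}\label{prop:wrongway}
If $\deg\Lambda$ is a unit, the composite $S \to \colim_i I_i$ is a $p$-adic equivalence.
\end{prop}

\begin{proof}
The spectra $W_{m,i}^{-\nu}$ are uniformly bounded below, and $H\FF_p$ has finitely many cells in each dimension. Hence smashing with $H\FF_p$ commutes with the limit over $m$. By Lemma~\ref{lem:EM} and the Thom isomorphism,
$$ H_j(I_i;\FF_p) \cong \operatorname{Hom}\bigl(H^{j+d}_c(U_i;\FF_p),\FF_p\bigr). $$
The transition maps are dual to corestriction. By \S\ref{subsec:deg}, the mod $p$ homology of $\colim I_i$ is $\FF_p$, concentrated in degree $0$, and it is detected by any $u_i$.

The map $S \to S^{M_i} \simeq M_i^{-TM_i}$ carries the generator of $H_0(S)$ to the fundamental class of $M_i$. Its image in $H_0(I_i;\FF_p)$ therefore pairs with $u_i$ to give $\deg\Lambda$. So the composite is a mod $p$ homology isomorphism between bounded below spectra.
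\end{proof}

\subsection{Descent}

In this subsection, smash products and colimits involving $E$ are formed in the $K(n)$-local category. We use two standard facts.
\begin{enumerate}
\item There are compatible $G_i$-Galois extensions $E^{hU_i}$ of $S_{K(n)}$, with $\colim_i E^{hU_i} \simeq E$ equivariantly \cite{DH,Rog}. In particular $(E^{hU_i})^{hG_i} \simeq S_{K(n)}$, and $E \wedge E^{hU_i}$ is coinduced from $E$, with counit the multiplication map.
\item For a finite group, $K(n)$-local homotopy fixed points agree with homotopy orbits \cite{HS}. They therefore commute with colimits and smash products.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:split}(1)]
For a system $Y$ define
$$ \Psi(Y) := \colim_i\, (Y_i \wedge E^{hU_i})^{hG_i}. $$
Then $\Psi(S) \simeq S_{K(n)}$. Since $M_i$ is a finite complex and $(M_i)_{hG_i} \simeq B\Lambda$, we also have
$$ \Psi(S^M) \simeq \colim_i\, (E^{hU_i})^{h\Lambda} \simeq E^{h\Lambda}. $$
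For the second equivalence, note that $\Lambda$ has a normal subgroup of finite index whose classifying space is a finite complex. So $(-)^{h\Lambda}$ commutes with colimits. Under these identifications, $\Psi(S) \to \Psi(S^M)$ is the unit map.

For any $Y$, consider the composite
$$ E \wedge (Y_i \wedge E^{hU_i})^{hG_i} \longrightarrow Y_i \wedge E \wedge E^{hU_i} \longrightarrow Y_i \wedge E. $$
It is an equivalence by the two facts above, and it is compatible with the transition maps. Hence there is a natural equivalence $E \wedge \Psi(Y) \simeq E \wedge \colim_i Y_i$.

Proposition~\ref{prop:wrongway} now shows that $\Psi(S) \to \Psi(I)$ becomes an equivalence after smashing with $E$. It is therefore an equivalence. Applying $\Psi$ to (\ref{eq:systems}) gives maps
$$ S_{K(n)} \longrightarrow E^{h\Lambda} \longrightarrow \Psi(I) $$
whose composite is an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}(2)]
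Suppose that the degree is a unit. For a finite $p$-primary $G$-module $A$, put
$$ \Psi_A(Y) := \colim_{i \gg 0}\, (Y_i \wedge HA)^{hG_i}, $$
now in ordinary spectra. Then $\pi_{-s}\Psi_A(S) = H^s_c(G;A)$ and $\pi_{-s}\Psi_A(S^M) = H^s(\Lambda;A)$. For $Y=S$ and $Y=I$, the spectra $Y_i \wedge HA$ have homotopy only in degrees $-d,\dots,0$. So the colimit of the homotopy fixed point spectral sequences converges, and takes the form
$$ H^s_c\bigl(G; H_t(\colim Y_i; A)\bigr) \Rightarrow \pi_{t-s}\Psi_A(Y). $$
By Proposition~\ref{prop:wrongway}, $\Psi_A(S) \to \Psi_A(I)$ is an equivalence. This gives a natural retraction. It passes to $E_t = \lim E_t/\mathfrak{m}^jE_t$, because the cohomology groups of $G$ and $\Lambda$ with finite coefficients are finite.

Conversely, suppose there is a natural retraction, and take $A=\Map(G_i,\FF_p)$. We get a $G_i$-invariant retraction of $H^d_c(U_i;\FF_p) \to H^d(M_i;\FF_p)$. Every invariant functional on $H^d(M_i;\FF_p)$ is a multiple of evaluation on $[M_i]$. Hence $\langle u_i,[M_i] \rangle$ is nonzero modulo $p$.
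\end{proof}

\section{Computations}\label{sec:comp}

\subsection{A finite criterion}

Let $(p^*,e) = (p,p-1)$ for $p$ odd, and $(p^*,e)=(4,2)$ for $p=2$.

\begin{prop}\label{prop:crit}
Every $\LL_k$ lies in $\ZZ_p$. They are all units if and only if the following hold:
\begin{enumerate}
\item[(a)] $\log_p\alpha \sim p\,w_F$;
\item[(b)] $\frac12 L(-e,\chi) \sim p^*e$;
\item[(c)] $L(1-j,\chi^j)$ is a $p$-adic unit for $2 \le j \le p-2$.
\end{enumerate}
\end{prop}

For even $j$, condition (c) says that $p$ is regular.

\begin{proof}
By Theorem~\ref{thm:degree} with $n=1$, $\LL_1$ is a degree, and so lies in $\ZZ_p$. It is a unit exactly when (a) holds.

The even character $\theta := \chi\omega$ has order $e$. For a nonzero integer $k$ put $\cZ(k) := \frac12 L_p(1-k,\theta^k)$. For $k \ge 2$ the interpolation property gives $\cZ(k) \sim \frac12 L(1-k,\chi^k)$, and so
$$ \LL_k \sim \cZ(k)\,\cZ(1-k). $$
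We recall two facts from \cite[\S 7.2]{Was}. If $e \mid k$, then $\cZ(k) \sim (p^*k)^{-1}$. Otherwise $\cZ(k) = g((1+p^*)^{1-k}-1)$, where $g \in \ZZ_p[[t]]$ depends only on $k$ modulo $e$.

Suppose that $k \not\equiv 0,1 \pmod e$. Then both factors of $\LL_k$ are integral, and their residues depend only on $k$ modulo $e$. All such $\LL_k$ are units exactly when (c) holds.

For the residue class of $1$, we have $g(0) = \frac12(1-\chi(p))L(0,\chi) = 0$, because $p$ splits. Write $g=tg_1$. For $j \equiv 1 \pmod e$ we then have
$$ \cZ(j) \sim p^*(j-1)\, g_1((1+p^*)^{1-j}-1), \qquad \cZ(1-j) \sim (p^*(j-1))^{-1}. $$
So if $k \equiv 0$ or $1 \pmod e$, then $\LL_k$ is a unit times a value of $g_1$ on $p\ZZ_p$. It is integral, and is a unit if and only if $g_1(0)$ is. Taking $j=e+1$ shows that this is equivalent to (b).
\end{proof}

\subsection{The case of $p \le 13$}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
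By Theorems~\ref{thm:degree} and~\ref{thm:split}, it suffices to check the conditions of Proposition~\ref{prop:crit}. The six primes are regular. The remaining data are in the following table, in which $\pp$ is the prime above $p$ not containing $\alpha$. The $L$-values are read off from
$$ \sum_{a \ge 1} \chi(a)\exp(-at) = \sum_{j \ge 0} L(-j,\chi)\,\frac{(-t)^j}{j!}. $$
$$
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c|c|l}
p & d_F & \alpha & \text{image in } \ZZ_p & L(-2,\chi),\ L(-4,\chi),\ \dots,\ L(-e,\chi) \\ \hline
2 & -7 & \frac{1+\sqrt{-7}}{2} & 3 \bmod 8 & -\frac{16}{7} \\
3 & -8 & 1+\sqrt{-2} & 5 \bmod 9 & -3 \\
5 & -4 & 2+i & 9 \bmod 25 & -\frac12,\ \frac52 \\
7 & -3 & 2+\sqrt{-3} & 39 \bmod 49 & -\frac29,\ \frac23,\ -\frac{14}{3} \\
11 & -8 & 3+\sqrt{-2} & 105 \bmod 121 & -3,\ 57,\ -2763,\ 250737,\ -36581523 \\
13 & -4 & 3+2i & 32 \bmod 169 & -\frac12,\ \frac52,\ -\frac{61}{2},\ \frac{1385}{2},\ -\frac{50521}{2},\ \frac{2702765}{2}
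\end{array}
$$
For $p=2$ we have $\log_2\alpha \sim 4 = p\,w_F$ and $\frac12L(-2,\chi) \sim 8$, and (c) is empty.

For the five odd primes, $\alpha^{p-1}$ is congruent modulo $p^2$ to $7$, $11$, $8$, $100$ and $27$ respectively. None of these is $1$, which gives (a). In each of these rows the last $L$-value is divisible by $p$ exactly once, and the others are units. This gives (b) and (c).
\end{proof}

\subsection{The case of height $2$}

Here only one $L$-value has to be a unit, and we can find $F$ by a filtration argument of the kind used in \cite{AB}.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
By Theorem~\ref{thm:degree}, the degree of $\Gamma^1 \times \ell^\ZZ$ is $\LL_2 \sim \cZ(2)\cZ(-1)$, up to a unit. Since $\zeta(-1)=-1/12$, the first factor is a unit. The second is congruent modulo $p$ to $\cZ(p-2) \sim L(3-p,\chi)$. So we must find an $F$ in which $p$ splits and for which $L(3-p,\chi)$ is a unit.

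Let $r=p-2$, and let $\mathcal{H} = \sum_{N \ge 0} H(r,N)q^N$ be Cohen's Eisenstein series of weight $r+\frac12$ and level $4$ \cite{Coh}. Its constant term is $\zeta(1-2r)$. For $N>0$, the coefficient $H(r,N)$ is an integer multiple of $L(1-r,\chi)$, where $\chi$ is the character of $\QQ(\sqrt{-N})$. These $L$-values are $p$-integral, since $\chi\omega^r$ is nontrivial for $p \ge 5$. By Kummer's congruence and our hypothesis, the constant term is a unit.

Let $\vartheta = \sum_{a \in \ZZ} q^{a^2}$. The reduction $f$ of $\mathcal{H}\vartheta^p$ modulo $p$ is a nonzero form of weight $3(p-1)/2$ on $\Gamma_1(4)$. Its filtration $\fil(f)$ is therefore $3(p-1)/2$ or $(p-1)/2$. In either case $p \nmid \fil(f)+j$ for $0 \le j \le (p-1)/2$. The operator $\Theta = q\,d/dq$ raises the filtration by exactly $p+1$ whenever the filtration is prime to $p$ \cite{Katz}. Hence
$$ \fil(\Theta^{(p+1)/2}f) > \fil(\Theta f). $$

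Suppose that $p \mid H(r,N)$ whenever $-N$ is a nonzero square modulo $p$. Then $\Theta^{(p+1)/2}\mathcal{H} \equiv \pm\Theta\mathcal{H}$. Since $\vartheta^p$ is congruent to a series in $q^p$, the same relation holds for $f$, a contradiction. So $H(r,N)$ is a unit for some such $N$, and we take $F=\QQ(\sqrt{-N})$.
\end{proof}

\subsection{Irregular primes}

At large primes the $L$-values obstruct the splitting of spectra, and not only that of cohomology.

\begin{prop}\label{prop:irreg}
Suppose that $2p-2>n^2$ and that $p$ divides $\LL_2 \cdots \LL_n$. Then $S_{K(n)} \to E^{h\Gamma}$ has no retraction.
\end{prop}

\begin{proof}
We have $n \ge 2$ and $p>n+1$, so $G$ has no $p$-torsion. Thus $\Gamma$, $G$, and the open subgroups of $G$ satisfy Poincar\'e duality in dimension $d$ for finite $p$-primary modules $A$.

By strong approximation, the closure $\bar\Gamma$ contains $\OO_\pp^1$. Its index in $G$ is the index of the closure of $\mu_F\alpha^\ZZ$ in $\ZZ_p^\times$, which is $\LL_1$ up to a unit. So $\Gamma \to \bar\Gamma$ has degree $\LL_2 \cdots \LL_n$ up to a unit. Duality identifies both $H^d_c(\bar\Gamma;A)$ and $H^d(\Gamma;A)$ with the coinvariants $A_\Gamma$, and restriction with multiplication by this degree. Consequently $H^d_c(G;A) \to H^d(\Gamma;A)$ kills every element of order $p$.

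Take $A=E_0V$ for a generalized Moore spectrum $V$ of type $n$. The group $H^d_c(G;A)=A_G$ is nonzero, since $A$ maps onto $\FF_{p^n}$ and then by the trace onto $\FF_p$. The descent spectral sequences for $V \wedge S_{K(n)}$ and $V \wedge E^{h\Gamma}$ vanish above the line $s=d$, and the first collapses by sparseness. An element of order $p$ on its top line gives a nonzero element in the kernel of $\pi_{-d}(V \wedge S_{K(n)}) \to \pi_{-d}(V \wedge E^{h\Gamma})$.
\end{proof}

For example, $691$ divides $\zeta(-11)$. So at $p=691$ and $n=12$ there is no retraction for any choice of $F$.

\subsection{Comparison with $Q(\ell)$}

Let $C$ be a supersingular elliptic curve, and let $E$ now be the Morava $E$-theory of its formal group. For $N>1$ prime to $p$, put $\Gamma_N := \operatorname{End}(C)[1/N]^\times$. At $p=2$, the group $\Gamma_{15}$ is the one generated by the isogenies underlying both $Q(3)$ and $Q(5)$.

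\begin{prop}\label{prop:nogo}
For every $p$ and $N$, the map $\pi_{-3}S_{K(2)} \to \pi_{-3}E^{h\Gamma_N}$ is rationally zero, although its source is rationally nonzero. In particular $S_{K(2)} \to E^{h\Gamma_N}$ has no retraction.
\end{prop}

\begin{proof}
By \cite{BSSW}, the descent spectral sequence identifies $\pi_{-3}S_{K(2)} \otimes \QQ$ with $H^3_c(\GG_2;\QQ_p)$, which is spanned by $\Laz\tau_2$.

The group $\Gamma_N$ acts cocompactly, with finite stabilizers $K$, on a product of buildings. Each $E^{hK}$ has rational homotopy $(E_* \otimes \QQ)^K$. So the rationalized descent spectral sequence for $E^{h\Gamma_N}$ converges, with $E_2$-term $H^s(\Gamma_N;E_t) \otimes \QQ$. This vanishes for $t \neq 0$, because the central element $N$ acts on $E_t$ by a scalar different from $1$. It therefore suffices to show that $\Laz\tau_2$ restricts to zero in $H^3(\Gamma_N;\QQ_p)$.

As in Lemma~\ref{lem:rational}, the restriction is pulled back along the regular representation from an additive class on $GL(\ZZ_{(p)})$. That class is zero, since $K_3(\ZZ_{(p)}) \otimes \QQ = 0$.
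\end{proof}

Taking Galois fixed points does not change the conclusion, since they inject on homotopy groups. The proof also shows why an imaginary quadratic field is needed in our construction: $K_3(F)$ has rank one, while $K_3(\QQ)$ is finite.

\end{document}
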